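# Computing girth in minor-closed classes of matroids

Claude

*Autonomous unpublished manuscript*

**Abstract.** Geelen, Gerards and Whittle conjectured that girth can be computed in polynomial time in every proper minor-closed class of binary matroids, and they proposed an extension to all finite fields. We prove both statements with a zero-error randomized algorithm, and we give a deterministic algorithm running in time $n^{O(\log\log n)}$. For low-rank perturbations of graphic matroids we obtain deterministic polynomial time, answering a question of Geelen and Kapadia. We also characterize the minor-closed classes that have polynomially many near-minimum circuits, and we prove the logarithmic girth conjecture of Geelen, Gerards and Whittle. The proofs do not use the matroid structure theorem.

## 1. Introduction

Let $M$ be a matroid on a set $E$ of $n\ge2$ elements, with positive weights $w$. Its *girth* $g$ is the least weight of a circuit. A circuit is *$\alpha$-minimum* if its weight is at most $\alpha g$. The *nullity* of $X\subseteq E$ is $\nu(X)=|X|-r(X)$.

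With unit weights, the girth of the column matroid of a matrix $A$ is the minimum distance of the code $\ker A$. Computing it is NP-hard over every finite field [26, 5]. Geelen, Gerards and Whittle [10] made the following conjectures, given here with their numbering.

- **5.1.** Girth is computable in polynomial time in every proper minor-closed class of binary matroids.
- **5.2.** The same holds over any finite field, for every minor-closed class that does not contain all matroids over the prime subfield.
- **5.3.** The same holds for binary matrices $A+P$, where $A$ is the incidence matrix of a graph and $P$ has bounded rank.
- **5.5.** A cosimple $\mathrm{GF}(q)$-representable matroid with no $M(K_t)^*$-minor has girth $O_{q,t}(\log r(M))$.

### Previous results

*Algorithms.* Seymour's decomposition theorem gives a polynomial algorithm for regular matroids (see [4]). Geelen and Kapadia [11] gave bounded-error randomized algorithms for the girth and cogirth of the matroids in Conjecture 5.3, and asked for deterministic ones. Cong, Xu and Zhao [6] derandomized the cogirth case. Chandrasekaran, Chekuri and Zhu [4] showed that random deletion finds shortest circuits in regular matroids, and remarked that this extends to their bounded-rank perturbations. They asked whether it works in every proper minor-closed class of binary matroids.

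*Counting.* Cographic and graphic matroids have $n^{O(\alpha)}$ $\alpha$-minimum circuits, by Karger [16] and Subramanian [24]. Subramanian asked which other matroids have polynomially many. For regular matroids, Gurjar and Vishnoi [14] obtained $n^{O(\alpha^2)}$. This was improved to $n^{O(\alpha)}$ in [4] and to $(O(n))^{2\alpha}$ by Streit [23]. Gurjar and Vishnoi asked about general minor-closed classes over finite fields.

*Distance bounds.* Nelson and van Zwam [20] used the structure theorem announced in [10] to show that the classes in Conjecture 5.2 contain no asymptotically good codes. For girth–nullity bounds in regular matroids see [4], which also credits Knauer.

### New results

Call a minor-closed class *tame* if it omits some uniform matroid and, for each prime $p$, omits some $\mathrm{GF}(p)$-representable matroid. No representability is assumed.

The classes in Conjectures 5.1 and 5.2 are tame. Indeed, the $\mathrm{GF}(q)$-representable matroids omit $U_{2,q+2}$, and they omit $\mathrm{PG}(2,p)$ whenever $p\nmid q$. Conjecture 5.2 is stated for represented matroids, but this makes no difference: projective geometries of rank at least three over the prime subfield are uniquely representable up to row operations and column scaling.

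Our algorithms take an independence oracle and positive rational weights. We suppress polynomial factors in the bit length of the weights.

**Theorem 1.** *Fix a tame class $\mathcal M$ and $\alpha\ge1$. For $M\in\mathcal M$, the girth and the list of all $\alpha$-minimum circuits can be computed*

*(a) by a randomized algorithm that is always correct and runs in expected polynomial time;*

*(b) deterministically in time $n^{O(\log\log n)}$.*

Part (a) establishes Conjectures 5.1 and 5.2 for zero-error randomized algorithms. The hypothesis is sharp over finite fields, since a minor-closed class that is not tame contains all matroids over the prime subfield, where the problem is NP-hard.

We do not obtain deterministic polynomial time for every tame class. We do obtain it in the following two cases. The first proves Conjecture 5.3 as stated, together with its analogue for frame matroids.

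**Theorem 2.** *Fix $q$, $t$ and $\alpha$. The $\alpha$-minimum circuits of $M$ can be listed in deterministic polynomial time if*

*(a) $M$ is represented over $\mathrm{GF}(q)$ by $A+P$, where $A$ has at most two nonzero entries per column and $\operatorname{rank}P\le t$ (the matrices need not be given); or*

*(b) $M$ is $\mathrm{GF}(q)$-representable and has no $M(K_t)$-minor.*

The next theorem answers Subramanian's question for all minor-closed classes.

**Theorem 3.** *Let $\mathcal M$ be a minor-closed class.*

*(a) If $\mathcal M$ is tame, there is a function $f$ such that every weighted $M\in\mathcal M$ has at most $n^{f(\alpha)}$ $\alpha$-minimum circuits.*

*(b) If $\mathcal M$ is tame and $M\in\mathcal M$ is represented over $\mathrm{GF}(q)$ by $A$, then for all $\alpha\ge1$ at most $n^{O(\alpha)}$ vectors of $\ker A$ have support of weight at most $\alpha g$. The implied constant depends only on $\mathcal M$ and $q$.*

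*(c) If $\mathcal M$ is not tame, the number of minimum circuits is not polynomially bounded on $\mathcal M$, even with unit weights.*

**Theorem 4.** *For each tame class $\mathcal M$ there is a constant $K$ such that every weighted $M\in\mathcal M$ with a circuit satisfies*
$$g\cdot\nu(X)\le K\,w(X)\ln n\qquad\text{for all }X\subseteq E.$$
*Moreover, Conjecture 5.5 holds (for rank at least two).*

Thus every $[n,k,d]$ code in a class as in Conjecture 5.2 satisfies $kd=O(n\log n)$. Cycle codes of cubic graphs of logarithmic girth show that this is tight.

### Method

Davies, Hatzel, Knauer, McCarty and Ueckerdt [7] proved Conjecture 5.4 of [10] by reading a growth rate theorem as a bound on a shatter function. We use their idea twice.

First, contracting most of a basis shows that a set of weight $\beta g$ has nullity polynomial in $\beta$. In particular, a union of $j$ near-minimum circuits has nullity polynomial in $j$. Second, the growth rate theorem for the *dual* of this union shows that the $j$ circuits have only polynomially many Venn regions.

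Hence **the near-minimum circuits have bounded VC-dimension**. The remaining results follow by sampling.

## 2. Near-minimum circuits have bounded VC-dimension

Fix a tame class $\mathcal M$. Constants may depend on it. In the lemmas, $n\ge2$ may be any upper bound on the size of the ground set, so they apply to restrictions with the same $n$.

**Theorem 5** (Geelen and Nelson [12]). *Let $a\ge1$. Suppose a minor-closed class does not contain all uniform matroids of rank $a+1$, and for no prime power $q$ contains all $\mathrm{GF}(q)$-representable matroids. Then there is $c$ such that every rank-$r$ member can be covered by at most $(r+1)^c$ sets of rank at most $a$.*

A tame class satisfies these hypotheses for all large $a$, and its dual class is also tame. So we may fix integers $a,c\ge1$ with the following property.

> **(G)** If $N\in\mathcal M$ or $N^*\in\mathcal M$, then $E(N)$ is covered by at most $(r(N)+1)^c$ flats of rank at most $a$.

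**Lemma 6.** *There is a constant $c_0$ with the following property. Suppose every circuit of $M\in\mathcal M$ has weight at least $\gamma>0$. If $\beta\ge1$ and $w(X)\le\beta\gamma$, then $\nu(X)\le c_0\beta^{2c}$.*

*Proof.* Let $B$ be a basis of $M|X$, let $F=X\setminus B$, and let $k=|F|=\nu(X)$. Assume $k\ge1$. Put
$$h=\lceil\beta\ln(2(a+1)k^{a+1})\rceil,\qquad m=(a+1)h.$$
Sample elements of $X$ independently, with probability proportional to weight, in $a+1$ rounds of $h$ samples each. Let $Y$ be the set of sampled elements.

Fix $J\subseteq F$ with $|J|=a+1$, so that $\nu(B\cup J)=a+1$. Suppose that at the start of a round the unsampled part of $B\cup J$ contains a circuit. The round misses that circuit with probability at most $e^{-h/\beta}$. If it hits the circuit, the nullity of the unsampled part decreases. Therefore $(B\cup J)\setminus Y$ is dependent with probability at most $(a+1)e^{-h/\beta}$.

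There are at most $k^{a+1}$ sets $J$. By the union bound we can fix $Y$, with $|Y|\le m$, such that $(B\cup J)\setminus Y$ is independent for every $J$.

The minor $(M|X)/(B\setminus Y)$ has rank at most $m$. In this minor, any $a+1$ elements of $F\setminus Y$ are independent. So each flat of rank at most $a$ contains at most $a$ of these elements, and (G) gives
$$k\le m+a(m+1)^c=O\big(\beta^c\ln^c(2k)\big)=O\big(\beta^c\sqrt k\big).$$
Hence $k=O(\beta^{2c})$. ∎

A family of sets *shatters* $T$ if every subset of $T$ is the intersection of $T$ with a member of the family. By the Sauer–Shelah lemma [22], a family on at most $n$ points that shatters no set of size $D$ has at most $\sum_{i<D}\binom ni\le n^D$ members.

**Lemma 7.** *For each $\alpha\ge1$ there is $f(\alpha)$ with the following property. If every circuit of $M\in\mathcal M$ has weight at least $\gamma>0$, then $M$ has at most $n^{f(\alpha)}$ circuits of weight at most $\alpha\gamma$.*

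*Proof.* Suppose these circuits shatter a set $T$ of size $2^j$, where $j\ge1$. Label the elements of $T$ bijectively by $\{0,1\}^j$. Choose circuits $C_1,\dots,C_j$ of weight at most $\alpha\gamma$ such that $C_i\cap T$ consists of the elements whose $i$th bit is $1$.

Let $X=C_1\cup\dots\cup C_j$ and $N=(M|X)^*$. By Lemma 6,
$$r(N)=\nu(X)\le c_0(j\alpha)^{2c}.$$
Each $H_i=X\setminus C_i$ is a hyperplane of $N$. Define the *pattern* of $e\in X$ to be $\{i:e\in H_i\}$. The $2^j-1$ elements of $T\cap X$ have distinct patterns.

Let $F$ be a flat of $N$ of rank at most $a$. For $e\in F$ put
$$F_e=F\cap\bigcap_{i:\,e\in H_i}H_i.$$
Then $e\in H_i$ if and only if $F_e\subseteq H_i$, so $F_e$ determines the pattern of $e$. Intersecting a flat with a hyperplane that does not contain it lowers its rank. Hence $F_e$ is the intersection of $F$ with at most $a$ of the $H_i$. It follows that at most $(j+1)^a$ patterns occur in $F$.

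Applying (G) to $N$ gives
$$2^j-1\le\big(c_0(j\alpha)^{2c}+1\big)^c(j+1)^a.$$
This fails for some $j=j(\alpha)$. For that $j$ no set of size $2^j$ is shattered, and we may take $f(\alpha)=2^{j(\alpha)}$. ∎

Taking $\gamma=g$ proves **Theorem 3(a)**.

**Proof of Theorem 3(c).** Suppose first that the class contains all uniform matroids. The matroid $U_{j,2j}$ has $\binom{2j}{j+1}$ minimum circuits.

Otherwise the class contains all $\mathrm{GF}(p)$-representable matroids for some prime $p$. Consider the Reed–Muller code of polynomials of degree at most $j(p-1)$ on $\mathrm{GF}(p)^{2j}$. It has length $n=p^{2j}$ and minimum distance $p^j$ [18]. It contains the indicator function of every $j$-dimensional subspace. So the matroid of its parity-check matrix has at least $p^{j^2}=n^{j/2}$ minimum circuits. ∎

## 3. Random deletion

For an integer $s\ge1$, an *$s$-circuit* is a minimal set of nullity $s$. By minimality, an $s$-circuit is the union of its $s$ fundamental circuits with respect to any of its bases.

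Let $g_s(S)$ be the least weight of an $s$-circuit contained in $S$, with $g_s(S)=\infty$ if $\nu(S)<s$.

**Lemma 8.** *Let $M\in\mathcal M$, $S\subseteq E$, and $g_s(S)\ge\gamma>0$.*

*(i) There is $Z\subseteq S$ with $|Z|<s$ such that every circuit in $S\setminus Z$ has weight at least $\gamma/s$.*

*(ii) The set $S$ contains at most $n^{b(s)}$ $s$-circuits of weight at most $2\gamma$, where $b(s)=s\,f(3s)$.*

*Proof.* (i) While a circuit of weight less than $\gamma/s$ remains, delete one of its elements. If this happened $s$ times, the union of the $s$ circuits would have weight less than $\gamma$. It would also have nullity at least $s$, since each deletion lowers its nullity. This contradicts $g_s(S)\ge\gamma$.

(ii) Add $\gamma/s$ to the weight of each element of $Z$. Every circuit in $S$ now has weight at least $\gamma/s$, and a circuit of old weight at most $2\gamma$ has new weight at most $3\gamma$. By Lemma 7 there are at most $n^{f(3s)}$ such circuits. Each $s$-circuit being counted is a union of $s$ of them. ∎

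Let $E_\tau$ be the random set containing each $e\in E$ independently with probability $\exp(-\tau w(e))$. Random deletion of this kind was studied for graphs in [19] and for regular matroids in [4]. Our analysis doubles the girth in rounds, as in the isolation argument of Fenner, Gurjar and Thierauf [9].

**Lemma 9.** *If $M\in\mathcal M$ and $g_s(E)\ge\gamma>0$, then for all $\tau>0$,*
$$\Pr[\nu(E_\tau)\ge s]\le n^{b(s)+3}\,e^{-\tau\gamma/2}.$$

*Proof.* Write $b=b(s)$ and $u=\tau\gamma/2-b\ln n-2$. Since $e^2<n^3$, it suffices to bound the probability by $e^{-u}$. We may assume $u>0$. For $i\ge0$ put
$$\tau_i=\frac{b\ln n+u+i+1}{2^i\gamma}.$$
Then $\sum_i\tau_i=\tau$. So $E_\tau$ can be generated by independent rounds, where round $i$ keeps each remaining element $e$ with probability $\exp(-\tau_iw(e))$.

Let $S_i$ be the set remaining before round $i$, and suppose $g_s(S_i)\ge2^i\gamma$. By Lemma 8, $S_i$ contains at most $n^b$ $s$-circuits of weight at most $2^{i+1}\gamma$. Each survives the round with probability at most $\exp(-\tau_i2^i\gamma)$. Hence $g_s(S_{i+1})\ge2^{i+1}\gamma$, except with probability at most $e^{-u-i-1}$.

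These failure probabilities sum to less than $e^{-u}$. If no round fails, then $g_s(E_\tau)=\infty$. ∎

Take $s=1$, and set $K=4(b(1)+5)$ and $\tau_0=K\ln n/(2g)$. By Lemma 9, $E_{\tau_0}$ is dependent with probability at most $n^{-2}$. Therefore
$$\mathbb E\,\nu(E_{\tau_0})\le\tfrac12.\tag{1}$$

**Proof of Theorem 4.** We always have $\nu(X)\le\nu(E_{\tau_0})+|X\setminus E_{\tau_0}|$. Taking expectations gives $\nu(X)\le\frac12+\tau_0w(X)$. Since $\nu(X)$ is a nonnegative integer, $\nu(X)\le2\tau_0w(X)$. This is the stated inequality.

For Conjecture 5.5, note that the $\mathrm{GF}(q)$-representable matroids with no $M(K_t)^*$-minor form a tame class. Let $M$ be a cosimple member of rank $r\ge2$, with unit weights.

Geelen and Whittle [13] proved that there is $L=L(q,t)$ such that every simple $\mathrm{GF}(q)$-representable matroid of rank $k$ with no $M(K_t)$-minor has at most $Lk$ elements. Applied to $M^*$, this gives $n\le L\nu(E)$.

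If $n\le2r$, the inequality gives $g\le KL\ln(2r)$. Otherwise restrict $M$ to any $2r$ elements. This restriction has nullity at least $r$, so it has a circuit of size at most $2K\ln(2r)$. ∎

The next lemma is a form of Samorodnitsky's inequality [21]; see [1] for larger alphabets. We include a proof.

**Lemma 10.** *For any weighted matroid and any $q\ge2$, we have $\mathbb E\,q^{\nu(E_{q\tau})}\le q^{\mathbb E\,\nu(E_\tau)}$.*

*Proof.* Let $\lambda\in[0,1]$. Expanding the exponential gives
$$\frac{q^\lambda-1}{q-1}=\sum_{j\ge1}\pi_j\lambda^j,\qquad \pi_j=\frac{(\ln q)^j}{j!\,(q-1)}.$$
The $\pi_j$ form a probability distribution with mean $q\ln q/(q-1)\le q$. By Jensen's inequality the sum is at least $\lambda^q$. Thus $1+(q-1)\lambda^q\le q^\lambda$.

If $\xi$ is a Bernoulli variable with mean $\lambda^q$ and $x\in[0,1]$, concavity now gives
$$\mathbb E\,q^{x\xi}\le(\mathbb E\,q^\xi)^x\le q^{x\lambda}.$$
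This is the desired inequality in one coordinate, for any function whose increments lie in $[0,1]$. Nullity has such increments, and averaging over a coordinate preserves this property. Apply the inequality to one coordinate at a time, with $\lambda=\exp(-\tau w(e))$. ∎

**Proof of Theorem 3(b).** Exactly $q^{\nu(S)}$ vectors of $\ker A$ are supported in $S$. By Lemma 10 and (1),
$$\sum_{x\in\ker A}\exp\big(-q\tau_0\,w(\operatorname{supp}x)\big)=\mathbb E\,q^{\nu(E_{q\tau_0})}\le\sqrt q.$$
Each vector whose support has weight at most $\alpha g$ contributes at least $n^{-qK\alpha/2}$. So there are at most $\sqrt q\,n^{qK\alpha/2}$ such vectors. ∎

## 4. The zero-error algorithm

### Reduction to small integer weights

We may assume that $\alpha$ is an integer and that $M$ has a circuit. Put $\kappa=2(\alpha+1)$. All our algorithms solve the following problem.

> **Core problem.** Given positive integer weights of total $n^{O(1)}$ and a positive integer $\gamma\le g$, list all circuits of weight at most $d=\kappa\gamma$.

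To see that this suffices, let $\mu$ be the least number such that $\{e:w(e)\le\mu\}$ is dependent. Then $\mu\le g\le n\mu$. Delete all elements heavier than $\alpha n\mu$, and put
$$w'(e)=\lceil nw(e)/\mu\rceil\le\alpha n^2.$$
The new girth satisfies $g'\ge ng/\mu\ge n$. Every original $\alpha$-minimum circuit has new weight at most $\alpha ng/\mu+n\le(\alpha+1)g'$.

Solve the core problem for $w'$ with $\gamma=1,2,4,\dots$, stopping when the list contains a circuit of weight at most $2\gamma$. The promise $\gamma\le g'$ holds at every call. At the last call $g'\le2\gamma$, so the list contains all the required circuits. Finally, filter the list using the original weights.

We also use the following observation.

> **(L)** If $\nu(S)=k$, then all circuits in $S$ can be listed in time $n^{k+O(1)}$.

Indeed, every circuit in $S$ is a fundamental circuit for some basis of $S$. It is therefore the unique circuit of $S\setminus Y$ for some set $Y$ of size $k-1$.

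### Proof of Theorem 1(a)

By Lemma 6 with $\beta=8\kappa$, there is a constant $s$ such that $g_s(E)\ge8d$. Put $b=b(s)$ and $\ell=\lceil2\ln(2dn^{b+3})\rceil$. The algorithm is as follows.

1. Give each element $e$ exactly $\ell w(e)$ tokens. Colour the tokens independently and uniformly from $[d]\times[2\ell]$.
2. For each $i\in[d]$ and each $\ell$-element set $J\subseteq[2\ell]$, let $S_{i,J}$ be the set of elements with no token coloured in $\{i\}\times J$.
3. If some $S_{i,J}$ has nullity at least $s$, restart. Otherwise use (L) to list the circuits in every $S_{i,J}$, and output those of weight at most $d$.

*Correctness.* A set $C$ of weight at most $d$ has at most $\ell d$ tokens. For some $i$, at most $\ell$ of them have colours in $\{i\}\times[2\ell]$. Hence $C\subseteq S_{i,J}$ for some $J$. This holds for every colouring, so the output is always complete.

*Running time.* There are at most $d4^\ell=n^{O(1)}$ sets $S_{i,J}$, so each attempt takes polynomial time. Each $S_{i,J}$ is distributed as $E_\tau$ with
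$$\tau=-\ell\ln\Big(1-\frac1{2d}\Big)\ge\frac{\ell}{2d}.$$
By Lemma 9 with $8d$ in place of $\gamma$, the probability of a restart is at most
$$d\,4^\ell\,n^{b+3}e^{-2\ell}\le d\,n^{b+3}e^{-\ell/2}\le\tfrac12.$$
The expected number of attempts is at most two. ∎

## 5. Deterministic algorithms

In this section weights are positive integers of total $W$, and each element $e$ owns $w(e)$ tokens.

We use the standard expander-walk sampler [25, Chapter 4]. For $\rho\ge1$ and $0<\delta<1/2$, it maps a seed of $\rho+O(\log(1/\delta))$ bits, in polynomial time, to points $y_1,\dots,y_T\in\{0,1\}^\rho$, where $T=O(\log(1/\delta))$. For each $U\subseteq\{0,1\}^\rho$ of density at most $1/8$, the probability that more than $T/4$ of the points lie in $U$ is at most $\delta$.

**Lemma 11.** *Given the weights and positive integers $d,H$, one can construct in time polynomial in $W,d,H$ a family $\mathcal D$ of subsets of $E$ with the following property. Let $w(C)\le d$, and let $\mathcal F$ be any family of at most $H$ sets, each of weight at least $128d$. Then some $D\in\mathcal D$ is disjoint from $C$ and meets every member of $\mathcal F$.*

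*Proof.* Let $m$ be a power of two with $8d\le m<16d$. Select tokens pairwise independently, each with probability $1/m$, using a random string $y$ of $O(\log(2Wd))$ bits. Let $D_y$ be the set of elements that own a selected token.

The union bound gives $\Pr[D_y\cap C\ne\emptyset]\le1/8$. For $F\in\mathcal F$, Chebyshev's inequality gives $\Pr[D_y\cap F=\emptyset]\le m/w(F)\le1/8$.

Apply the sampler with $\delta=1/(2H+2)$. Let $\mathcal D$ consist of all unions $\bigcup_{j\in I}D_{y_j}$, over all seeds and all $I\subseteq[T]$. This family has polynomial size.

For some seed, each of the at most $H+1$ bad events above occurs at no more than $T/4$ indices. For that seed take $I=\{j:D_{y_j}\cap C=\emptyset\}$. The corresponding union avoids $C$. Since $|I|\ge3T/4$, it meets every $F\in\mathcal F$. ∎

The next lemma is the tree-packing method of Karger [17], applied to a truncation as in [6].

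**Lemma 12.** *Let $s\ge0$ and $m\ge1$ be integers, and suppose $\nu(X)\le s+w(X)/m$ for all $X\subseteq S$. Then the circuits in $S$ of weight at most $d$ can be listed deterministically in time $(Wm)^{O(1)}n^{O(s+d/m)}$. Without the hypothesis, the procedure either lists them or reports failure within the same time.*

*Proof.* By (L) we may assume $\nu(S)>s$. Let $\Omega$ be the set of tokens of $S$. For $U\subseteq\Omega$, let $X_U$ be the set of elements of $S$ with no token in $U$.

Truncate $(M|S)^*$ to rank $\nu(S)-s$, and replace each element by its tokens in parallel. The resulting matroid on $\Omega$ has rank function
$$\rho(U)=\nu(S)-\max\{\nu(X_U),s\}.$$
By hypothesis, $m(\rho(\Omega)-\rho(U))\le w(X_U)\le|\Omega\setminus U|$ for all $U$. This is Edmonds' condition for the existence of $m$ disjoint bases [8]. The matroid partition algorithm finds such bases $U_1,\dots,U_m$ in polynomial time, or reports that they do not exist.

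Each $X_{U_j}$ has nullity at most $s$. A circuit $C\subseteq S$ of weight at most $d$ has at most $d/m$ tokens in some $U_j$, so $|C\setminus X_{U_j}|\le d/m$. Apply (L) to every set $X_{U_j}\cup Y$ with $Y\subseteq S$ and $|Y|\le d/m$. ∎

### Proof of Theorem 1(b)

By Lemma 6, choose a constant $s$ with $g_s(E)\ge128d$. Let $\mathcal D$ be given by Lemma 11 with $H=n^{b(s)}$. Put $\gamma_i=2^i\cdot128d$, and let $R$ be the least positive integer with $2^R\ge Ks\ln n$.

For every sequence $D_1,\dots,D_R\in\mathcal D$, run Lemma 12 on $E\setminus(D_1\cup\dots\cup D_R)$ with $m=128d$. Output all circuits found. Since $R=O(\log\log n)$, this takes time $n^{O(\log\log n)}$.

Let $C$ be a circuit of weight at most $d$. We construct sets $S_i\supseteq C$ with $g_s(S_i)\ge\gamma_i$, starting from $S_0=E$. By Lemma 8(ii), $S_i$ contains at most $H$ $s$-circuits of weight at most $2\gamma_i$. Each has weight at least $128d$, so some $D_{i+1}\in\mathcal D$ meets them all and avoids $C$. Set $S_{i+1}=S_i\setminus D_{i+1}$.

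By Lemma 8(i), deleting fewer than $s$ elements from $S_R$ leaves girth at least $\gamma_R/s$. So Theorem 4 gives, for every $X\subseteq S_R$,
$$\nu(X)\le s+\frac{Ks\ln n}{\gamma_R}\,w(X)\le s+\frac{w(X)}{128d}.$$
Thus Lemma 12 succeeds on $S_R$ and finds $C$. ∎

### Proof of Theorem 2(a)

We show that one application of Lemma 11 suffices. The trail counting below adapts Subramanian's argument [24].

The matroids represented over $\mathrm{GF}(q)$ with at most two nonzero entries per column form a minor-closed class. Such a matrix of rank $r$ has at most $2r$ nonzero rows, and hence $O(r^2)$ distinct columns. So this class omits large projective geometries and is tame.

Let $N$ be the matroid of $A$. Nullities in $M$ and $N$ differ by at most $t$. Hence every $(t+1)$-circuit of $N$ is dependent in $M$ and has weight at least $\gamma$. By Lemma 8(i), there is a set $Z$ with $|Z|\le t$ such that $N'=N\setminus Z$ has girth at least $\gamma'=\gamma/(t+1)$. By Lemma 6, there is a constant $s$ such that every $s$-circuit of $N'$ has weight at least $128d$.

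View the rows of $A$ as vertices and the columns of $N'$ as edges. A column with one nonzero entry is a loop at that row, and a zero column is a loop at a new vertex. At most $2n$ vertices are non-isolated. Any subgraph with more edges than vertices is dependent.

*Every circuit of $N'$ is the edge set of a trail.* The subgraph formed by a circuit is connected, has minimum degree at least two, and has at most one more edge than it has vertices. It therefore has at most two vertices of odd degree, and so has an Euler trail.

*The trails of weight less than $128d$ have only $n^{O(1)}$ distinct edge sets.* Call a trail *light* if its weight is less than $\gamma'/6$. Let $U$ be the union of the light trails starting at a vertex $u$, and take a shortest-path tree of $U$ rooted at $u$.

Suppose two edges of $U$ lie outside this tree. Together with the at most four tree paths from $u$ to their ends, they form a subgraph of weight less than $\gamma'$ with more edges than vertices. This contradicts the girth of $N'$.

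So the binary cycle space of $U$ has dimension at most one. Consequently, the light trails with given ends have at most two distinct edge sets. A trail of weight less than $128d=O(\gamma')$ splits greedily into $O(1)$ light trails and single edges. This proves the count.

Now let $\mathcal F$ consist of

- the edge sets of trails of weight at least $128d$ whose weight drops below $128d$ when the last edge is removed; and
- the $s$-circuits of $N'$ that are unions of $s$ circuits, each of weight less than $128d$.

By the two facts above, $|\mathcal F|\le H$ for a fixed polynomial $H=H(n)$. Every member of $\mathcal F$ has weight at least $128d$.

Suppose $S\subseteq E$ contains no member of $\mathcal F$. Then every circuit of $N'$ in $S\setminus Z$ has weight less than $128d$, and so $S\setminus Z$ contains no $s$-circuit of $N'$. Therefore $\nu_M(S)<s+2t$.

The algorithm constructs $\mathcal D$ from Lemma 11, which requires only the weights, $d$ and $H$. It then applies (L) to each set $E\setminus D$ of nullity less than $s+2t$. By Lemma 11, every circuit of weight at most $d$ lies in one of these sets. ∎

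### Proof of Theorem 2(b)

We may assume $t\ge4$. The argument of [7] removes the logarithm from Theorem 4 in this case. We recall it.

First take unit weights and $3\le g<\infty$. Represent $M$ by $[I\mid A]$, with basis $B$. For $e\notin B$ let
$$F_e=\{(b,A_{b,e}):A_{b,e}\ne0\}\subseteq V=B\times\mathrm{GF}(q)^\times.$$
Keeping only $j$ rows corresponds to contracting the rest of $B$. By the theorem of Geelen and Whittle quoted in Section 3, this leaves $O(j)$ distinct columns. So the sets $F_e$ have $O(j)$ distinct intersections with any $j$-element subset of $V$.

Two columns of $A$ differ in at least $g-2$ rows, since together with the corresponding basis elements they form a dependent set. So the pairwise symmetric differences of the $F_e$ have size at least $\delta=g-2$, where $1\le\delta\le|V|$.

Haussler's packing lemma [15] says that a family with these two properties has $O(|V|/\delta)$ members. Hence $g\,\nu(E)\le K'n$ for a constant $K'=K'(q,t)\ge2$. This is also true when $g\le2$.

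Replacing each element $e$ by $w(e)$ elements in series preserves representability. It creates no $M(K_t)$-minor, because $M(K_t)$ is cosimple. Applying the bound to restrictions therefore gives
$$\gamma\,\nu(X)\le K'w(X)\qquad\text{for all }X\subseteq E.$$
If $\gamma<K'$, then $d$ is bounded and exhaustive search solves the core problem. Otherwise apply Lemma 12 with $S=E$, $s=0$ and $m=\lfloor\gamma/K'\rfloor$. Since $d/m\le2\kappa K'$, this takes polynomial time. ∎
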